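# The Jordan property for automorphism groups of varieties fails exactly from dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popov asked whether the automorphism group of every algebraic variety, or at least of every affine variety, is Jordan. We answer both questions negatively. The cotangent bundle of the symmetric square of a punctured elliptic curve is a smooth affine fourfold on which all the Heisenberg groups over $\mathbb Z/n$ act faithfully. We also prove that the automorphism group of every variety of dimension at most three is Jordan, settling the case left open by Bandman and Zarhin.

## 1. Introduction

Varieties are irreducible and defined over an algebraically closed field $k$ of characteristic zero. A group is *Jordan* if there is a constant $J$ such that each of its finite subgroups has an abelian subgroup of index at most $J$. Requiring the abelian subgroup to be normal gives the same notion.

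Popov asked the following in 2010 ([P1, Questions 2.14 and 2.30]; see also [P3, Question 1]).

> Is there a variety $X$ such that $\operatorname{Aut}(X)$ is not Jordan? Is there an affine one?

### Previous results

The group $\operatorname{Aut}(X)$ was known to be Jordan in the following cases.

* $\dim X\le2$ (Popov [P1]; Bandman–Zarhin [BZ1]).
* $X$ is projective (Meng–Zhang [MZ]).
* $X$ is not uniruled, or has irregularity zero (Prokhorov–Shramov [PS], together with Birkar [Bi]).
* $X$ is a quasi-projective threefold not birational to $E\times\mathbb P^2$ with $E$ an elliptic curve (Bandman–Zarhin [BZ2]).

Zarhin [Z] showed that $\operatorname{Bir}(E\times\mathbb P^1)$ is not Jordan, but his finite groups act biregularly on varying models. The 2025 survey [LMZ] lists Popov's question as open, with no counterexample known.

### New results

Let $H_n$ be the group of upper unitriangular $3\times3$ matrices over $\mathbb Z/n$.

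**Theorem A.** *Let $E$ be an elliptic curve with origin $o$, and let*
$$X=T^*\operatorname{Sym}^2(E\setminus\{o\}).$$
*Then $X$ is a smooth affine fourfold, and $\operatorname{Aut}(X)$ contains $H_n$ for every $n\ge2$. Consequently $\operatorname{Aut}(X\times\mathbb A^{d-4})$ is not Jordan for any $d\ge4$.*

**Theorem B.** *The automorphism group of every variety of dimension at most three is Jordan.*

Thus four is the least dimension of a counterexample, both among affine varieties and among all varieties.

### Method

Our arguments have parallels with two ideas in Popov's *Tori in the Cremona groups* [P2], which does not consider the Jordan property.

The first is that a failure of cancellation produces exotic tori in an automorphism group, detected by their fixed loci [P2, Remark 3]. We present one variety as a vector bundle over infinitely many non-isomorphic surfaces. The groups $H_n$ lie in the normalizers of the resulting tori.

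The isomorphisms come from Danielewski's fibre product trick; Dubouloz [D] proved related isomorphisms over $\mathbb P^1$. The use of theta groups is due to Zarhin [Z]. Csikós, Pyber and Szabó [CPS] transported these groups to a fixed smooth manifold by trivializing bundles differentiably.

The second idea is to make a group of automorphisms algebraic by finding a finite-dimensional invariant space of functions, using the filtration at a fixed point [P2, Lemma 12 and Theorem 5]. Theorem B also involves finite-dimensional invariant spaces, over an elliptic curve, together with topological arguments for the case where the generic fibre is affine.

## 2. Proof of Theorem A

Write $\mathcal O(d)=\mathcal O_E(d\cdot o)$, and let $V(d)\to E$ be its total space. **In this section $\times$ denotes the fibre product over $E$.**

**Lemma 1.** *Let $f\colon Z\to E$ be a morphism with $Z$ affine.*

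1. *If $P\to E$ is a torsor under the line bundle $\mathcal O(d)$, then $Z\times P\cong Z\times V(d)$ over $Z$.*
2. *If $i+j=i'+j'$, then $Z\times V(i)\times V(j)\cong Z\times V(i')\times V(j')$ over $Z$.*

*Proof.* Part 1 holds because $H^1(Z,f^*\mathcal O(d))=0$.

For part 2, take $m$ large and choose sections of $\mathcal O(m-i)$ and $\mathcal O(m-j)$ with no common zero. They give an exact sequence
$$0\to\mathcal O(i+j-m)\to\mathcal O(i)\oplus\mathcal O(j)\to\mathcal O(m)\to0 .$$
Its pullback to $Z$ splits, and its outer terms depend only on $m$ and $i+j$. ∎

Put $Y=\operatorname{Sym}^2(E\setminus\{o\})$. It is the symmetric square of a smooth affine curve, so it is a smooth affine surface. Let $s\colon Y\to E$ be the sum map.

**Lemma 2.** *The map $s$ is a torsor under $\mathcal O(-1)$, and $T^*Y\cong Y\times V(1)\times V(0)$.*

*Proof.* The sum map $\operatorname{Sym}^2E\to E$ is a $\mathbb P^1$-bundle. The surface $Y$ is the complement of the section $\sigma\colon x\mapsto\{o,x\}$.

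The pullback of the divisor $\sigma(E)$ to $E^2$ is $\{x_1=o\}+\{x_2=o\}$. Restricting to $\{x_1=o\}$ shows that the normal bundle of the section is $\mathcal O(1)$. The complement of a section in a $\mathbb P^1$-bundle is a torsor under the dual of the normal bundle. This proves the first assertion.

It follows that $\Omega_{Y/E}\cong s^*\mathcal O(1)$. Since $Y$ is affine and $\Omega_E$ is trivial, the cotangent sequence splits as $\Omega_Y\cong s^*\mathcal O(1)\oplus\mathcal O_Y$. ∎

Fix $n\ge2$ and pull $Y$ back along multiplication by $n$:
$$Y_n=\{(e,y): e\in E,\ y\in Y,\ ne=s(y)\}\longrightarrow E,\qquad (e,y)\mapsto e .$$
This surface has three properties.

* It is affine, being finite over $Y$.
* It is a torsor under $[n]^*\mathcal O(-1)\cong\mathcal O(-n^2)$.
* The group $E[n]$ acts on it by $(e,y)\mapsto(e+\tau,y)$.

Define
$$X_n=Y_n\times V(n)\times V(n^2-n).$$

**The variety $X_n$ is isomorphic to $X$.** Apply Lemma 1 twice with $Z=Y_n$, and then twice with $Z=Y$:
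$$\begin{aligned}
X_n&\cong Y_n\times V(-1)\times V(n^2+1)\\
&\cong Y_n\times Y\times V(n^2+1)\\
&\cong Y\times V(-n^2)\times V(n^2+1)\\
&\cong Y\times V(1)\times V(0)\ \cong\ X .
\end{aligned}$$

**The group $H_n$ acts faithfully on $X_n$.** Let $\mathcal G_n$ be the theta group of $\mathcal O(n)$. It consists of the fibrewise linear automorphisms of $V(n)$ that cover translations of $E$. By [M, §23], it is a central extension
$$1\to k^*\to\mathcal G_n\to E[n]\to0$$
whose commutator pairing on $E[n]\cong(\mathbb Z/n)^2$ is nondegenerate.

Lift a basis of $E[n]$ to elements of order $n$; this is possible because $k^*$ is divisible. Their commutator is a primitive $n$-th root of unity, so they generate a copy of $H_n$.

Let $\mathcal G_n$ act on $Y_n$ through $E[n]$, on $V(n)$ tautologically, and on $V(n^2-n)$ by the $(n-1)$-st tensor power. These three actions cover the same action on $E$, so they define an action on $X_n$. It is faithful because the projection $X_n\to V(n)$ is surjective and equivariant.

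Hence $H_n\subset\operatorname{Aut}(X)$ for every $n$. An abelian subgroup of $H_n$ has isotropic image in $E[n]$, and this image has order at most $n$. So the subgroup has index at least $n$ in $H_n$. This proves Theorem A. ∎

**Remarks.**

1. Let $T_n\cong\mathbb G_m^2$ scale the two line bundle factors of $X_n$. It is centralized by $H_n$, and its fixed locus is $Y_n$. The quotient of $\operatorname{Pic}Y_n\cong\operatorname{Pic}E$ by its maximal divisible subgroup is $\mathbb Z$, and the canonical class maps to $n^2$. So the $Y_n$ are pairwise non-isomorphic, and the $T_n$ are pairwise non-conjugate in $\operatorname{Aut}(X)$.
2. The variety $X$ is the product of $\mathbb A^1$ with the affine threefold $Y\times V(1)$. By Theorem B, taking the product with a line can therefore destroy the Jordan property.
3. The construction works unchanged in characteristic $p$ for $n$ prime to $p$.

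## 3. Threefolds: reductions and tools

We now prove Theorem B. From here on, $X$ is any variety of dimension at most three, and $\times$ has its usual meaning.

A failure of the Jordan property is witnessed by countably many finite subgroups. These are defined over a countable algebraically closed field, so we may assume $k=\mathbb C$.

We may replace $X$ by its smooth locus. A normal variety has finitely many maximal quasi-projective open subsets (Benoist [Be]), and their intersection is invariant under all automorphisms. So we may assume that $X$ is smooth and quasi-projective. By [BZ2], we may then assume that $X$ is birational to $E\times\mathbb P^2$.

The projection to $E$ is a morphism $a\colon X\to E$, and every automorphism of $X$ descends to $E$. The automorphisms that induce translations form a subgroup $\Gamma$ of finite index. Call an element *vertical* if it acts trivially on $E$. Put $K=\mathbb C(E)$. The generic fibre $X_K$ is a $K$-rational surface.

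We use **Serre's theorem** [S, Theorem 5.3]: there is an integer $J$ such that every finite subgroup of a plane Cremona group in characteristic zero has a normal abelian subgroup of rank at most two and index dividing $J$.

If the image of $\Gamma$ in $E$ is finite, Serre's theorem finishes the proof. It remains to prove the following.

**Proposition 3.** *Let $a\colon X\to E$ be a morphism from a smooth complex threefold, with $K$-rational generic fibre. Let $\Gamma\subset\operatorname{Aut}(X)$ cover an infinite group of translations of $E$. Then $\Gamma$ is Jordan.*

Since $E$ has no nonempty finite $\Gamma$-invariant subset, we have the following principle.

> **(∗)** A $\Gamma$-invariant condition on points of $E$ that holds at all but finitely many points holds at every point.

In particular, $a$ is smooth and surjective, and all its fibres $X_e$ are irreducible.

### 3.1. Reduction to commutators

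A *test pair* is a pair $x,y\in\Gamma$ such that $G=\langle x,y\rangle$ is a finite $p$-group for some prime $p$ and $z=[x,y]$ is central in $G$. The element $z$ is vertical. We write $q$ for its order.

The word *bounded* always means bounded in terms of $X$ and $\Gamma$ alone.

**Lemma 4.** *If $q$ is bounded over all test pairs, then $\Gamma$ is Jordan.*

*Proof.* We first show that every finite $F\subset\Gamma$ has a nilpotent subgroup of class at most two and bounded index. This is a special case of Guld's theorem [G]; we include a direct argument.

Let $F_1$ be the vertical subgroup of $F$. The quotient $F/F_1$ is abelian with at most two generators. By Serre's theorem, every finite subgroup of $\Gamma$ therefore has at most $r$ generators, for a fixed $r$. Moreover, the subgroup $A$ generated by the $J$-th powers in $F_1$ is abelian, normal in $F$, and of index at most $J^3$ in $F_1$.

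We claim that the centralizer of $A$ in $F$ has bounded index, possibly after replacing $A$ by a subgroup of index at most four that is normal in $F$. It suffices to find an $F$-stable set of boundedly many characters of $A$ with trivial common kernel.

By equivariant resolution and the equivariant minimal model program over $E$, the group $F$ acts semilinearly on a smooth projective model $T$ of $X_K$. Here $T$ is a del Pezzo surface or an equivariant conic bundle $\pi\colon T\to B$ over a curve of genus zero. The action is $\mathbb C$-linear, so it fixes all roots of unity.

* If $T$ is del Pezzo, take the weights of $A$ on $H^0(T,-3K_T)$.
* If $T$ is a conic bundle, let $A'$ be the kernel of the action of $A$ on $B$. It acts faithfully on the rank three bundle $\pi_*\mathcal O(-K_T)$. If $|A/A'|\le4$, replace $A$ by $A'$ and take its weights on this bundle. Otherwise $A/A'$ is cyclic and has exactly two geometric fixed points on $B$. Take the weights of $A$ on the tangent lines of $B$ and on the fibres of the bundle at these two points.

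This proves the claim.

The commutator subgroup of $F/A$ has bounded order. So each of its $r$ generators has boundedly many conjugates, and its centre has bounded index. Intersect the preimage of this centre with the centralizer of $A$. The result is a subgroup $F'$ of bounded index and class at most two.

The group $F'$ is the product of its Sylow subgroups. By hypothesis, all its commutators have order dividing a fixed integer $m$. Since $[x^m,y]=[x,y]^m$ in $F'$, all $m$-th powers are central. So the centre of $F'$ has index at most $m^r$. ∎

The rest of the paper bounds $q$. For a fixed integer $m$ we may replace $(x,y)$ by $(x^m,y^m)$. This replaces $z$ by $z^{m^2}$ and changes $q$ by a bounded factor. We call this *passing to powers*. It lets us move $x$ and $y$ into any given subgroup of $G$ of bounded index.

We use four standard facts.

**(F1)** If $G$ acts on a fixed projective variety, then after passing to powers $z$ acts trivially on it. This follows from [MZ, Theorem 1.6], which says that automorphism groups of projective varieties are Jordan. The same holds for actions on a fixed vector bundle $\mathcal F$ over $E$, by considering $\mathbb P(\mathcal F\oplus\mathcal O)$.

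**(F2)** Finite groups of automorphisms of a fixed finitely generated abelian group have bounded order (Minkowski).

**(F3)** An automorphism of finite order of a variety is trivial if it fixes a point and acts trivially on the Zariski tangent space there. Indeed, it then acts trivially on every $\mathcal O/\mathfrak m^j$.

**(F4)** Suppose $G$ acts on a line bundle of degree $d$ over a smooth complete curve of genus one, covering translations. Then $z$ acts by a scalar $\lambda$ with $\lambda^{\max(1,|d|)}=1$. Indeed, the theta group is commutative if $d=0$, and is a central extension of the $|d|$-torsion subgroup otherwise [M, §23].

### 3.2. Finite-dimensional invariant spaces

**Lemma 5.** *Let $V\neq0$ be a finite-dimensional $K$-space of rational sections of $\omega_X^{\otimes m}$, where $m\ge0$. There is a vector bundle $\mathcal F$ on $E$, with generic fibre $V$, such that:*

1. *the group of $g\in\Gamma$ with $g^*V=V$ acts on $\mathcal F$;*
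2. *the group of $g\in\Gamma$ with $g^*V=f_gV$ for some $f_g\in\mathbb C(X)^*$ acts biregularly on $\mathbb P(\mathcal F)$, and the natural rational map $X\dashrightarrow\mathbb P(\mathcal F)$ is equivariant.*

*Proof.* Set
$$\mathcal F(U)=\{v\in V:\operatorname{ord}_{X_e}v\ge0\text{ for all }e\in U\}.$$
Let $v_1,\dots,v_l$ be a basis of $V$. For all but finitely many $e$, the $v_i$ have no pole along $X_e$ and have linearly independent restrictions to it. They then form a basis of $\mathcal F_e$.

At a remaining point $e$, rescale the $v_i$ by elements of $K^*$ so that they have no pole along $X_e$. Near a general point of $X_e$, the map $a$ is analytically the projection of a polydisc to a disc, and we may trivialize $\omega_X$. The $v_i$ are linearly independent on a general nearby fibre. So there are local holomorphic sections $s_1,\dots,s_l$ of $a$ with $\det(v_i\circ s_j)\not\equiv0$.

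If $v=\sum c_iv_i\in\mathcal F_e$, then each $v\circ s_j$ is holomorphic at $e$. Cramer's rule bounds the pole orders of the $c_i$. Thus $\mathcal F$ is coherent and torsion-free, hence a vector bundle.

Part 1 is clear from the definition. For part 2, let $t$ be the translation induced by $g$. Since the fibres of $a$ are reduced and irreducible, $v\mapsto f_g^{-1}g^*v$ gives an isomorphism
$$t^*\mathcal F\cong\mathcal F\Big(\sum_e\operatorname{ord}_{X_e}(f_g)\cdot e\Big).$$
The function $f_g$ is unique up to $K^*$, because $K$ is algebraically closed in $\mathbb C(X)$. So these isomorphisms define the required action on $\mathbb P(\mathcal F)$. ∎

## 4. A trichotomy and its first two cases

Let $S=X_{\bar K}$. This is a smooth rational surface, and $\mathcal O(S)=\mathcal O(X_K)\otimes_K\bar K$.

**Lemma 6.** *At least one of the following holds.*

* **(I)** *The semilinear action of $\Gamma$ on $X_K$ extends to a smooth projective completion $T$ of $X_K$.*
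* **(II)** *There is $\varphi\in\mathcal O(S)$ whose general fibre is $\mathbb P^1$, and $\operatorname{Frac}\mathcal O(S)=\bar K(\varphi)$.*
* **(III)** *The ring $\mathcal O(S)$ has transcendence degree two over $\bar K$.*

*Proof.* Call a smooth projective completion of $S$ *minimal* if its boundary contains no $(-1)$-curve. We do not require normal crossings. Minimal completions exist, by contraction.

Suppose the identity of $S$ extends to an isomorphism between any two minimal completions. Then every semilinear automorphism of $S$ extends to a minimal completion. Galois descent gives (I).

Otherwise there are minimal completions such that $S_1\dashrightarrow S_2$ is not a morphism. Resolve it by a shortest sequence of blow-ups $W\to S_1$, and let $\rho\colon W\to S_2$ be the resulting morphism. The last exceptional curve $R$ is not contracted by $\rho$, and $R'=\rho(R)$ lies in the boundary of $S_2$.

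Write $K_W=\rho^*K_{S_2}+\Xi$, where $\Xi$ is effective with support the exceptional locus of $\rho$. If $\Xi\cdot R=0$, then $R'$ is a $(-1)$-curve, which is excluded. Hence
$$K_{S_2}\cdot R'=-1-\Xi\cdot R\le-2,$$
and adjunction gives $R'^2\ge0$.

If $R'^2>0$, then $R'$ is nef and big, so (III) holds. If $R'^2=0$ and another boundary curve $R''$ meets $R'$, then $mR'+R''$ is nef and big for large $m$, and again (III) holds.

In the remaining case, $R'$ is a smooth rational curve with $R'^2=0$. It is the fibre over $\infty$ of a $\mathbb P^1$-fibration $\varphi\colon S_2\to\mathbb P^1$, and the whole boundary lies in finitely many fibres. This gives (II). ∎

### Case (I)

Fix a very ample divisor $H$ on $T$, and let $V=H^0(T,\mathcal O(H))\subset\mathbb C(X)$. By (F2), after passing to powers $G$ acts trivially on $\operatorname{Pic}T$.

By Lemma 5(2), $G$ then acts on the fixed projective variety $\mathbb P(\mathcal F)$. The action is faithful because $X$ maps birationally onto its image. By (F1), $q$ is bounded.

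### Case (II)

**An invariant $\mathbb P^1$-fibration.** The field $\operatorname{Frac}\mathcal O(X_K)$ is the function field of a genus zero curve dominated by a $K$-rational surface. It therefore equals $K(\psi)$ for some $\psi$.

Each element of $\Gamma$ transforms $\psi$ by a fractional linear substitution over $K$. Lemma 5(2), applied to $K+K\psi$, gives a ruled surface $Q\to E$ with an action of $\Gamma$ and an equivariant rational map $f\colon X\dashrightarrow Q$.

Restrict $f$ to its domain of definition. Let $Q^\circ\subset Q$ be the largest open set over which $f$ is smooth and proper with fibres $\mathbb P^1$. It is nonempty and $\Gamma$-invariant. Put $P=f^{-1}(Q^\circ)$ and $\Delta=Q\setminus Q^\circ$.

The set $\Delta$ is nonempty, because $\varphi$ omits the value $\infty$. By (∗), $\Delta\to E$ is finite étale. So $\Delta$ is a disjoint union of smooth curves of genus one.

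**A degree function.** Fix a component $C$ of $\Delta$. Its stabilizer in $\Gamma$ acts on $C$ by an infinite group of translations that preserve the normal bundle. Hence $C^2=0$. So $C$ is nef and orthogonal to every component of $\Delta$.

For $N\in\operatorname{Pic}Q^\circ$ we may therefore define $\deg N=\bar N\cdot C$, where $\bar N$ is any extension of $N$ to $Q$. If $N$ has a nonzero section, then $\deg N\ge0$.

Thus a nonzero map between line bundles on $Q^\circ$ cannot decrease degree. It follows that a split rank two bundle determines the larger and the smaller degree of its summands. Consequently, **if $P\cong\mathbb P(\mathcal O\oplus N)$ over $Q^\circ$, then $|\deg N|$ depends only on $P\to Q^\circ$.**

**Bounding $q$.** Pass to powers so that $G$ preserves each component of $\Delta$. We may assume $q\ge3$. By (F4), $z$ acts trivially on $C$ and on its normal bundle. By (F3), it acts trivially on $Q$.

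Again by (F3), $z$ has order $q$ on every fibre of $P\to Q^\circ$. The two fixed points in a fibre have distinct tangent eigenvalues $\lambda^{\pm1}$, of order $q$. So the fixed locus of $z$ in $P$ consists of two disjoint sections, each preserved by $G$. Let $N$ be the normal bundle of the section with eigenvalue $\lambda$. Then $P\cong\mathbb P(\mathcal O\oplus N)$, so $|\deg N|$ is bounded.

The group $G$ acts on $N$. The order of the rational isomorphism $g^*\bar N\dashrightarrow\bar N$ along a component of $\Delta$ is a homomorphism $G\to\mathbb Z$, hence zero. So $G$ acts on $\bar N|_C$, and $z$ acts there by $\lambda$. By (F4), $q$ is bounded.

## 5. Case (III)

### 5.1. Reduction to a smooth variety affine over $E$

By a theorem of Zariski [Za], the ring of regular functions on an open subset of a smooth projective surface in characteristic zero is finitely generated. So $\mathcal O(X_K)$ is a finitely generated $K$-algebra. It is integrally closed in $\mathbb C(X)$ and has transcendence degree two over $K$. Hence its fraction field is $\mathbb C(X)$.

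We claim that $X'=\operatorname{Spec}_E a_*\mathcal O_X$ is of finite type over $E$. Choose an affine open $U\subset E$ and a finitely generated normal $\mathcal O(U)$-subalgebra $R\subset\mathcal O(a^{-1}U)$ with $R\otimes K=\mathcal O(X_K)$. After shrinking $U$, the fibres of $\operatorname{Spec}R\to U$ are irreducible, and $a^{-1}U\to\operatorname{Spec}R$ is an isomorphism over their generic points.

An element of $\mathcal O(a^{-1}U)$ then has neither horizontal nor vertical poles on $\operatorname{Spec}R$. So $\mathcal O(a^{-1}U)=R$, and the claim follows from (∗).

Thus $X'$ is a normal variety, affine over $E$ and birational to $X$, with a faithful action of $\Gamma$.

Suppose $X'$ is singular, and let $\mathcal I$ be the ideal of its singular locus. That locus has dimension at most one. By (∗), it is finite over $E$, and the direct image of $\mathcal O/\mathcal I^2$ is a vector bundle on $E$. By (F1), after passing to powers $z$ acts trivially on $\mathcal O/\mathcal I^2$. Then $z=1$ by (F3), so $q$ is bounded.

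We may therefore replace $X$ by $X'$ and assume that **$X$ is smooth and $a$ is affine**. The new surface $S=X_{\bar K}$ is smooth, affine and rational. Fix an abstract field isomorphism $\bar K\cong\mathbb C$, and use it to regard $S$ as a complex surface. The group $Z=\langle z\rangle$ acts faithfully on $S$.

### 5.2. Isolated fixed points

**Lemma 7.** *The order $q$ is bounded over all test pairs for which some element of $Z$ has an isolated fixed point on $S$.*

*Proof.* Let $w$ be such an element. Since $w$ is vertical and of finite order, the fixed locus $X^w$ is smooth over $E$. By hypothesis it has a component $C$ of dimension one, which is then étale over $E$.

Smith's inequality [Br, Chapter III] says that the total mod $p$ Betti number of the fixed set of a finite $p$-group is at most that of the ambient manifold. For $X$ and $S$, these totals are bounded independently of $p$. Hence the following are bounded:

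* the number of components of $X^w$;
* the number of punctures of $C$;
* the degree of $C\to E$.

Since $w$ is central, $G$ permutes the components of $X^w$. After passing to powers, $G$ preserves $C$ and fixes each of its punctures.

If $C$ has a puncture, then $G$ fixes the image of that puncture in $E$. So $G$ is vertical, and Serre's theorem bounds $q$.

Otherwise $C\to E$ is finite étale of bounded degree. There are only finitely many such covers $E'\to E$. Since $a$ is affine and of finite type, $X$ is a closed subvariety of a vector bundle over $E$. So for each $E'$, the $E$-morphisms $E'\to X$ form a closed subset of a finite-dimensional space of sections.

Put $\mathcal N=T_{X/E}|_C$. Semicontinuity over these finitely many parameter spaces bounds $h^0(\mathcal N)$ and $h^0(\mathcal N^\vee)$. By Riemann–Roch, the degrees of $\mathcal N$ and of its direct summands are bounded in absolute value.

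The group $G$ acts on $C$ by translations, so $z$ fixes $C$ pointwise. By (F3), $z$ has order $q$ on $\mathcal N$. If it has two distinct eigenvalues there, apply (F4) to the two eigenbundles. If it acts by a scalar, apply (F4) to $\det\mathcal N$. In both cases $q$ is bounded. ∎

By Lemma 7 and (F2), after passing to powers we may assume:

> **(†)** No element of $Z$ has an isolated fixed point on $S$, and $Z$ acts trivially on $H^*(S,\mathbb Z)$ and on $H^2_c(S,\mathbb Z)$.

Both conditions persist when we pass to further powers. From now on, cohomology has integer coefficients.

### 5.3. The case where $\operatorname{Pic}S$ is not torsion

Fix a smooth projective completion $S_0$ of $S$ that dominates the projective closure of an affine embedding. Its boundary supports a divisor of positive self-intersection.

The boundary components do not span $\operatorname{Pic}(S_0)\otimes\mathbb Q$. So we can fix a nonzero $\alpha\in\operatorname{Pic}S_0$ orthogonal to all of them. By the Hodge index theorem, $\alpha^2<0$. We show that **$q$ divides $\alpha^2$**, by descending $\alpha$ to a quotient by $Z$.

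Choose a $Z$-equivariant smooth projective completion $\bar S$ that dominates $S_0$. Let $L$ be the pullback of $\alpha$, and let $B=\bar S\setminus S$. Since $S$ is an affine surface, $B$ is a connected curve. There is an exact sequence
$$0\to H^1(B)\to H^2_c(S)\to H^2(\bar S)\to H^2(B).$$

The bundle $L$ has degree zero on each component of $B$. So $L|_B$ is topologically trivial, and $c_1(L)$ comes from $H^2_c(S)$. By (†), $z$ fixes $c_1(L)$ and acts trivially on $H^1(B)$. As $\bar S$ is rational, $z^*L\cong L$. As $Z$ is cyclic, $L$ admits a $Z$-linearization.

**An invariant section on the boundary.** Choose a continuous nowhere vanishing section $\sigma$ of $L|_B$, and write $z\cdot\sigma=u\sigma$ with $u\colon B\to\mathbb C^*$. Then $\prod_{i=0}^{q-1}z^i\cdot u=1$. Hence $q[u]=0$ in the torsion-free group $H^1(B)$, and $u=\exp h$ for a continuous function $h$.

The sum $\sum_iz^i\cdot h$ is a constant in $2\pi\sqrt{-1}\,\mathbb Z$. After twisting the linearization by a character, we may assume that this sum is zero. A finite group has no higher cohomology with coefficients in a complex vector space. So $h=b-z\cdot b$ for a continuous function $b$, and the nowhere vanishing section $\exp(b)\,\sigma$ is invariant.

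Consequently, the stabilizer of each point of $B$ acts trivially on the fibre of $L$ at that point.

**Descent.** Let $w\in Z\setminus\{1\}$ fix a point of $S$. By (†), the component of $\bar S^w$ through that point is a complete curve. It meets $B$, since $S$ is affine. The element $w$ acts on $L$ along this curve by a constant scalar, which must therefore be $1$.

All stabilizers thus act trivially on the fibres of $L$. So $L$ descends to a line bundle $L'$ on $\bar S/Z$, and
$$\alpha^2=L^2=q\,L'^2 .$$
Since $L'^2$ is an integer, $q\le|\alpha^2|$.

### 5.4. The case where $\operatorname{Pic}S$ is torsion

**We may assume that $z$ fixes every unit on $S$.** The group $\Lambda=\mathcal O(S)^*/\bar K^*$ is free abelian of finite rank. The Galois group of $\bar K/K$ acts on it through a finite quotient.

Choose a finite Galois-stable set of generators of $\Lambda$. The $\bar K$-span of the corresponding units has the form $V\otimes\bar K$, for a finite-dimensional $K$-subspace $V\subset\mathcal O(X_K)$.

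The semilinear lifts to $S$ of elements of $G$ form an extension of $G$ by the Galois group. This extension acts on $\Lambda$ through a finite group. By (F2), after passing to powers, $x$ and $y$ have lifts that act trivially on $\Lambda$.

Then $G$ preserves $V$ and acts trivially on $\mathcal O(X_K)^*/K^*\subset\Lambda$. By Lemma 5(1) and (F1), after passing to powers again, $z$ acts trivially on $V$. It therefore fixes every unit on $S$.

**We may assume that all stabilizers have bounded order.** The bundle $\omega_S$ is torsion. Taking a norm from a finite extension of $K$ shows that $\omega_{X_K}$ is torsion. Fix $m\ge1$ and a nowhere vanishing section $\eta$ of $\omega_{X_K}^{\otimes m}$. The invariant differential on $E$ identifies $\omega_{X/E}$ with $\omega_X$ equivariantly.

The map $g\mapsto g^*\eta/\eta$ induces a homomorphism from the finite group $G$ to the lattice $\mathcal O(X_K)^*/K^*$. This homomorphism is trivial, so $G$ preserves the line $K\eta$. By Lemma 5(1) and (F1), after passing to powers, $z$ fixes $\eta$.

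Let $w\in Z$ fix a point of $S$. By (†), its tangent eigenvalues there are $1$ and some $\lambda$. Invariance of $\eta$ gives $\lambda^m=1$, so $w^m=1$ by (F3). Thus every stabilizer has order dividing $m$.

**Bounding $q$.** Let $\chi$ be a faithful character of $Z$, and let $c\in H^2(BZ)$ be its Chern class. Then $c^2$ generates $H^4(BZ)\cong\mathbb Z/q$. We estimate the kernel of the natural map to equivariant cohomology,
$$\iota\colon H^4(BZ)\to H^4_Z(S),$$
in two ways. We use that a complex affine surface, possibly singular, has no integral cohomology above degree two [H].

First, the trivial line bundle on $S$, linearized by $\chi^m$, descends to the affine surface $S/Z$. Since $H^4(S/Z)=0$, we get $\iota(m^2c^2)=0$. Hence
$$|\ker\iota|\ge q/m^2 .$$

Second, consider the spectral sequence
$$E_2^{i,j}=H^i(Z,H^j(S))\Rightarrow H_Z^{i+j}(S).$$
By (†), the coefficient modules are trivial. Since $H^3(S)=0$, the only differentials that can reach $E^{4,0}$ come from $E_2^{2,1}$ and $E_3^{1,2}$.

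For a smooth projective completion $S_0$ of $S$, we have $H^1(S_0)=0$ and $H^2(S_0)=\operatorname{Pic}S_0$. So $H^1(S)$ is the group of principal divisors supported on the boundary, and each of its classes is represented by a unit $S\to\mathbb C^*$.

These units are $Z$-invariant, so their classes lift to $H^1_Z(S)$. Hence $d_2$ vanishes on $E_2^{0,1}$. Since $H^1(S)$ is free, $E_2^{2,1}$ is spanned by products from $E_2^{2,0}$ and $E_2^{0,1}$. So $d_2$ vanishes on $E_2^{2,1}$ as well.

Finally, $E_2^{1,2}=\operatorname{Hom}(Z,H^2(S))$ has order at most $\tau=|H^2(S)_{\rm tors}|$. Hence $|\ker\iota|\le\tau$, and
$$q\le m^2\tau .$$

This bounds $q$ in the last case. Lemma 4 now gives Proposition 3, and Theorem B follows. ∎
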